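# Truly Subquadratic Diameter for Disk Graphs and for Geometric Graphs of Hereditarily Bounded VC-Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the exact diameter of the intersection graph of $n$ disks of arbitrary radii in $O(n^{2-1/30})$ time. No truly subquadratic algorithm was known even for deciding whether the diameter is at most 2. In the same time we compute all eccentricities, the Wiener index, and an exact distance oracle with constant query time. We also obtain truly subquadratic algorithms for pseudodisks of constant description complexity.

Both results follow from a general theorem about implicitly given graphs. It proves the VC-Dimension vs. Diameter Conjecture of Chan, Chang, Gao, Kisfaludi-Bak, Le and Zheng, in every dimension, for all object families with near-linear red–blue intersection detection. The main new ingredient is a counting lemma: if VC-dimension is bounded in all induced subgraphs, then almost all distances can be certified in bulk.

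## 1. Introduction

A geometric intersection graph is given by its $n$ objects and may have $\Theta(n^2)$ edges. For many object families, breadth-first search (BFS) takes $\tilde O(n)$ time, so the diameter takes $\tilde O(n^2)$ time. The central question is when *truly subquadratic* time $O(n^{2-\varepsilon})$ is possible. We write Diameter-$\Delta$ for the problem of deciding whether the diameter is at most $\Delta$.

The *distance VC-dimension* of a graph is the VC-dimension of its family of balls $\{v:\operatorname{dist}(v,t)\le r\}$. Chan et al. [7] conjectured that Diameter-$\Delta$ is truly subquadratic for objects of constant description complexity, in any dimension, whenever the $\Delta$-neighborhoods have bounded VC-dimension. They singled out disks as a test case.

### Previous results

| Graphs | Best previous bound for diameter |
|---|---|
| $m$ explicit edges, distance VC-dimension $d$ | $\tilde O(mn^{1-1/(2d)})$ [6], after [12, 13] |
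| unit disks | $n^{2-1/18+o(1)}$ [6] |
| axis-parallel squares | $\tilde O(n^{2-1/12})$ [6] |
| unit cubes in $\mathbb R^3$ | truly subquadratic for $\Delta\le 3$ [7] and for every fixed $\Delta$ [22] |
| **disks** | $\tilde O(n^2)$ [8]; subquadratic time open even for $\Delta=2$ [7] |
| **pseudodisks** | $\tilde O(n^2)$ exactly; $\tilde O(n^{2-1/14})$ with additive error 2 [4] |

Pseudodisk graphs have distance VC-dimension at most 4 [9]. The exact problem for them is raised in [5, 9]. They were known to have exact distance oracles of subquadratic size, but with no subquadratic construction [6]. For segments, triangles and unit balls in $\mathbb R^3$ there are conditional quadratic lower bounds [5, 7].

### New results

All graphs are unweighted and undirected. We assume the input graph is connected, which one BFS can test. Our algorithms are randomized and succeed with high probability.

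**Theorem 1.** For the intersection graph of $n$ disks in the plane, the following can be computed in $O(n^{2-1/30})$ time: the diameter, all eccentricities, the Wiener index (the sum of all distances), and an exact distance oracle with $O(1)$ query time.

For pseudodisks of constant description complexity in general position, the same holds with time $O(n^{2-\varepsilon})$, where $\varepsilon>0$ depends only on the description complexity.

The general theorem accesses a graph $G=(V,E)$ through two operations. Here $N[\cdot]$ is the closed neighborhood and $c$ is a constant.

- **(∃)** Given $A,B\subseteq V$, compute $B\cap N[A]$ in $\tilde O(|A|+|B|)$ time.
- **(∀)** Given $J\subseteq V$, compute $F_J=\bigcap_{p\in J}N[p]$ in $\tilde O(n+|J|^c)$ time.

Operation (∃) is red–blue intersection detection. Operation (∀) is available for all objects of constant description complexity (Section 6).

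Following [18, 9], $G$ has *distance-encoding VC-dimension* at most $d$ if, for each vertex $s$, the sets
$$\{(v,j)\in V\times\mathbb Z:\operatorname{dist}(v,t)-\operatorname{dist}(s,t)\le j\},\qquad t\in V,$$
form a family of VC-dimension at most $d$.

**Theorem 2.** Fix integers $c,d\ge1$, and let $G$ be an $n$-vertex graph supporting (∃) and (∀). Each of the following takes $\tilde O(n^{2-\varepsilon})$ time.

- **(a)** Computing all eccentricities, and hence the diameter, if every induced subgraph of $G$ has distance VC-dimension at most $d$.
- **(b)** Deciding Diameter-$\Delta$ for a fixed $\Delta\ge1$, if in every induced subgraph the balls of radius at most $\Delta$ have VC-dimension at most $d$.
- **(c)** Computing all eccentricities, the Wiener index and an exact distance oracle with $O(1)$ query time, if the hypothesis of (a) holds and $G$ has distance-encoding VC-dimension at most $d$.

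Here $\varepsilon=1/\max\{c,\ e(2d+4)+1\}$, with $e=2^{d+1}$ in (a) and (b), and $e=d$ in (c).

Deleting objects gives another intersection graph of the same family. So a VC-dimension bound for a family holds automatically in all induced subgraphs.

**Corollary 3.** Let $\mathcal F$ be a family of objects of constant description complexity, in any fixed dimension, that supports (∃). If the balls of radius at most $\Delta$ have bounded VC-dimension in the intersection graphs of $\mathcal F$, then Diameter-$\Delta$ is truly subquadratic for $\mathcal F$. If the distance VC-dimension is bounded, then computing the diameter is truly subquadratic.

Operation (∃) is supported, in particular, by:

- convex polytopes with facet normals in a fixed finite set, in any fixed dimension;
- planar topological disks in general position with near-linear union complexity, such as pseudodisks [15] and locally fat objects [2].

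**Scope.** We read the conjecture as a statement about object families and about balls of radius at most $\Delta$. Section 7 shows that a VC-dimension bound on the input graph alone does not suffice, under the hyperclique hypothesis. We do not settle the conjecture for families without (∃). For unit disks and squares, the specialized algorithms of [6] remain faster.

### The idea

The algorithms of [6] propagate compressed balls along edges. In dense graphs this needs data structures tailored to the shape of the objects. We replace those data structures by a counting argument.

A *next hop* of a pair $(p,t)$ is a neighbor $q$ of $p$ with $\operatorname{dist}(q,t)=\operatorname{dist}(p,t)-1$. We divide the sources $p$ into small *groups* with similar neighborhoods. We divide the targets $t$ into small *windows* with similar distance vectors. A pair can be handled in bulk if some next hop is adjacent to the whole group of $p$, or behaves identically for the whole window of $t$. The remaining pairs are *hard* and are tested individually.

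We prove that hard pairs are polynomially rare. Otherwise there is a grid of sources and targets in which each pair has a private next hop. Deleting private next hops then produces an induced subgraph with large VC-dimension.

We take the use of low-diameter decompositions, and of sampling to find similar distance vectors, from [6], which builds on [11, 12, 13]. Small pieces are handled by distance compression, as in [19, 18, 6].

## 2. Tools

We work on the real RAM, with constant-time operations on constant-degree algebraic curves. The notation $\tilde O$ hides powers of $\log n$, where $n$ is the size of the whole input. "With high probability" (w.h.p.) means with probability $1-n^{-C}$ for any desired constant $C$. We rely on polynomially many such events and assume that they all hold. Operation (∃) need only be correct w.h.p.

We use three classical facts.

- **Sauer–Shelah.** A family of VC-dimension $d$ has $O(m^d)$ traces on any $m$ points.
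- **Duality [3].** Any $m$ sets from such a family give the points $O(m^{2^{d+1}})$ distinct membership vectors.
- **Kővári–Sós–Turán [17].** Suppose a bipartite graph has $x$ left and $y$ right vertices, and no $a$ left vertices have $b$ common neighbors. Then it has at most $b^{1/a}xy^{1-1/a}+ay$ edges.

### Searching with (∃)

**Lemma 4.** Given $A,B\subseteq V$ and keys on $A$, we can find for every $b\in B$ a minimum-key vertex of $A\cap N[b]$, if there is one, in $\tilde O(|A|+|B|)$ total time.

*Proof.* Discard $B\setminus N[A]$. Split $A$ into lower and upper halves by key. Using (∃), send the vertices of $B$ in the closed neighborhood of the lower half to that half, and the others to the upper half. Recurse. ∎

The next lemma is a discrete form of the random shifts of Miller, Peng and Xu [20].

**Lemma 5.** Let $0<\theta\le 1/2$. In a graph with at most $n$ vertices, draw independent integers $x_u$ with $\Pr[x_u\ge i]=(1-\theta)^i$ for $i\ge0$. Assign each vertex $v$ to a center $u$ maximizing $x_u-\operatorname{dist}(u,v)$, breaking ties arbitrarily.

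Then w.h.p. every vertex is within distance $O(\theta^{-1}\log n)$ of its center. For each $v$, all of $N[v]$ has the same center with probability at least $(1-\theta)^3$.

*Proof.* The maximum is at least $x_v\ge0$. So the distance to the center is at most $\max_u x_u$, which is $O(\theta^{-1}\log n)$ w.h.p.

Fix $v$. For $u$ in its component, put $Y_u=x_u-\operatorname{dist}(u,v)$ and $M_u=\max_{u'\ne u}Y_{u'}$. If $Y_u\ge M_u+3$, then $u$ is the unique maximizer for every vertex of $N[v]$. These events are disjoint, and memorylessness gives
$$\sum_u\Pr[Y_u\ge M_u+3]\ \ge\ (1-\theta)^3\sum_u\Pr[Y_u\ge M_u]\ \ge\ (1-\theta)^3.\qquad∎$$

For $W\subseteq V$ and $f:W\to\mathbb Z\cup\{\infty\}$, define
$$f^W(v)=\min_{u\in W}\bigl(f(u)+\operatorname{dist}_{G[W]}(u,v)\bigr).$$

**Lemma 6.** All values $f^W(v)$, together with minimizers $u$, can be computed in $\tilde O(|W|)$ time. In particular, BFS from any set of vertices takes $\tilde O(n)$ time.

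*Proof.* As in [16, 4], we restrict each BFS step to a set of candidates. Apply Lemma 5 to $G[W]$ with $\theta=1/2$. The assignment is computed by $O(\log n)$ Bellman–Ford rounds, each using Lemma 4. Repeat this independently $O(\log n)$ times. We obtain clusters of total size $O(|W|\log n)$. W.h.p. every edge lies inside some cluster, and any two vertices of a cluster are at distance $O(\log n)$ in $G[W]$.

Compute the nonempty level sets $X_j$ of $f^W$ in increasing order. The set $X_{j+1}$ consists of the unvisited vertices that have $f=j+1$ or have a neighbor in $X_j$. Find the first kind from a sorted list. Find the second kind by Lemma 4, with $A=X_j$ and with $B$ the unvisited vertices of the clusters meeting $X_j$. Each such vertex inherits its neighbor's minimizer.

Each cluster meets $O(\log n)$ level sets, so the total time is $\tilde O(|W|)$. ∎

### Grouping the columns of a matrix

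We will need a guarantee for *every* row, because next hops may be concentrated on a few vertices.

**Lemma 7.** Let $M$ be a matrix with row set $X$ and column set $Y$, both of size at most $n$. Suppose any row or column can be computed in $\tilde O(n)$ time. Suppose also that the columns have at most $\pi(m)$ distinct restrictions to any set of at most $m$ rows.

Given $\rho\ge1$ and an integer $k\ge1$, we can partition $Y$ in $\tilde O(\rho n)$ time into at most
$$|Y|/k+\pi(O(\rho\log^2 n))$$
blocks of size at most $k$. For every row, the blocks on which it is not constant have total size at most $8k|Y|/\rho$.

*Proof.* A set $S$ of rows partitions $Y$ into classes of columns that agree on $S$. For a row $x$, choose a most frequent value in each class. Let $\operatorname{err}_S(x)$ count the entries of $x$ that differ from the chosen value of their class. Enlarging $S$ cannot increase this number.

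Choose $y$ uniformly from $Y$, and then $y'$ uniformly from the class of $y$. Put $\gamma_S(x)=\Pr[M_{xy}\ne M_{xy'}]$. Within a class, the probability of agreement is at most the largest relative frequency of a value. Hence $\operatorname{err}_S(x)\le\gamma_S(x)|Y|$.

Start with $S=\emptyset$ and $H=X$. While $H\neq\emptyset$, do the following.

1. Add $\Theta(\rho\log n)$ independent uniformly random rows of $H$ to $S$.
2. Draw $\Theta(\rho\log n)$ pairs $(y,y')$ as above and compute their columns. Remove from $H$ every row that disagrees on at most a $4/\rho$ fraction of these pairs.

After step 1, w.h.p. any two columns that differ on more than $|H|/\rho$ rows of $H$ lie in different classes. So the average of $\gamma_S$ over $H$ is at most $1/\rho$, and at least half of $H$ has $\gamma_S\le2/\rho$. By Chernoff bounds, step 2 w.h.p. removes all of these rows and no row with $\gamma_S>8/\rho$.

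Thus there are $O(\log n)$ rounds, and at the end $\operatorname{err}_S(x)\le8|Y|/\rho$ for every row $x$. Cut each class into blocks of size $k$ and at most one smaller block. A block on which $x$ is not constant contains an entry counted by $\operatorname{err}_S(x)$. This gives the claimed bound. ∎

## 3. Private grids

Put $a=d+1$ and $b=2^{d+1}$. A *private grid* consists of vertices $p_i,t_j,q_{ij}$ and integers $r_j$, for $i\in[a]$ and $j\in[b]$, such that for all indices:

1. $\operatorname{dist}(p_i,t_j)=r_j$;
2. $q_{ij}\in N[p_{i'}]$ if and only if $i'=i$;
3. $\operatorname{dist}(q_{ij},t_{j'})<r_{j'}$ if and only if $j'=j$.

We call the $r_j$ its *radii*. The next lemma is the only place where heredity is used.

**Lemma 8.** If $G$ has a private grid with all radii at most $D$, then in some induced subgraph the balls of radius at most $D$ shatter $d+1$ vertices.

*Proof.* The conditions give $\operatorname{dist}(q_{ij},t_j)=r_j-1$, and condition 2 shows that the $p_i$ are distinct. Also $r_j\ge2$, since otherwise $q_{1j}=t_j$ would be adjacent to $p_2$.

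List the subsets of $[a]$ as $X_1,\dots,X_b$. Let $H$ be induced by all $p_i$, all $t_j$, and one shortest path from $q_{ij}$ to $t_j$ for each pair with $i\in X_j$. We claim that
$$\operatorname{dist}_H(p_i,t_j)\le r_j\iff i\in X_j.$$
The implication from right to left is immediate.

For the converse, call a vertex $x$ *deep* if $\operatorname{dist}_G(x,t_{j'})\le r_{j'}-2$ for some $j'$. By condition 1, no deep vertex is adjacent to any $p_i$. Every vertex of $H$ is deep, or is some $p_{i'}$, or is some $q_{i'j'}$ with $i'\in X_{j'}$.

Let $x$ be the second vertex of a path in $H$ from $p_i$ to $t_j$ of length at most $r_j$. It is not deep, because it is adjacent to $p_i$. It is not any $p_{i'}$, because $\operatorname{dist}_G(x,t_j)<r_j$. So $x=q_{i'j'}$ with $i'\in X_{j'}$. Conditions 2 and 3 force $i'=i$ and $j'=j$. ∎

## 4. The main algorithm

### 4.1 Setting

Fix an integer $k\ge2$, a number $\kappa$ and a constant $e\ge1$, and put $\rho=\kappa k^2$. Assume
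$$\kappa\ge k^{\max\{d,3\}},\qquad (\rho k)^e\le n/k,\qquad k^c\le n. \tag{1}$$

We are given a partition of $V$ into $O(n/k)$ *pieces*. The *boundary* $\partial P$ of a piece $P$ consists of its vertices with a neighbor outside $P$. Its other vertices are *interior*. We assume $\sum_P|\partial P|=O(n/k)$.

Each piece comes with a set of *targets* $T_P\subseteq V$, an integer *offset* $o(t)$ for each target, and a *cap* $\Lambda\in\mathbb Z\cup\{\infty\}$. The goal is to represent the *labels*
$$\ell_t(v)=\min\{\operatorname{dist}(v,t)-o(t),\ \Lambda\},\qquad v\in P,\ t\in T_P.$$

A vertex $q$ *splits* a set $J$ if $N[q]$ contains some but not all of $J$. We make three assumptions.

- **Few patterns.** For every nonempty $S\subseteq P$, there are $\tilde O((|S|k)^e)$ distinct vectors $(\ell_t(v))_{v\in S}$ with $t\in T_P$.
- **No grid.** $G$ has no private grid with all radii at most $D$. Here $D\le\infty$ is an upper bound on $\operatorname{dist}(v,t)$ over all labels with $\ell_t(v)<\Lambda$.
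- **Grouping.** Any $K\subseteq V$ can be partitioned in $\tilde O(k^2n)$ time into $\tilde O((|K|+\kappa)/k)$ *groups* of size $O(k)$. For every $q\in V$, the groups split by $q$ have total size $O(|K|/k)$.

For a nonempty set $I\subseteq T_P$, called a *window*, define
$$m_I(v)=\min_{t\in I}\ell_t(v),\qquad U_I=\{v\in P:\ \ell_t(v)\text{ is not constant over }t\in I\}.$$
Vertices of $U_I$ are *unstable*, and the other vertices of $P$ are *stable*. The *description* of $I$ consists of $m_I$ on $P$, the set $U_I$, and the table of labels on $U_I\times I$. It gives any label on $P\times I$ in constant time.

**Proposition 9.** Under these assumptions, in $\tilde O(n^2/k)$ total time we can partition every $T_P$ into $\tilde O(n/k)$ windows and compute all their descriptions.

The rest of this section proves the proposition. We repeatedly use the following observation.

**Lemma 10.** Let $W\subseteq P$ and $t\in T_P$, and suppose $\ell_t\le f\le\Lambda$ on $W$. Suppose also that $f(v)=\ell_t(v)$ whenever $v=t$ or $(v,t)$ has a next hop outside $W$. Then $f^W=\ell_t$ on $W$.

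*Proof.* Labels change by at most one along an edge, so $f^W\ge\ell_t$. If $\ell_t(v)=\Lambda$, equality follows from $f(v)\le\Lambda$. Otherwise follow a shortest path from $v$ to $t$. Stop at $t$, or just before the path first leaves $W$. The label drops by one at each step, and $f=\ell_t$ at the stopping vertex. ∎

Let $f_t$ equal $\ell_t$ on $\partial P\cup(\{t\}\cap P)$, and equal $\Lambda$ elsewhere on $P$. Lemma 10 gives
$$f_t^P=\ell_t. \tag{2}$$

### 4.2 Preprocessing

Run BFS from every boundary vertex. This takes $\tilde O(n^2/k)$ time and gives access to all the functions $f_t$.

Sample a set $Z\subseteq V$ at rate $\min\{1,\Theta(\log n)/\kappa\}$. W.h.p. $|Z|=\tilde O(n/\kappa)$, and $Z$ meets every closed neighborhood of size greater than $\kappa$. Using Lemma 4, assign each interior vertex $p$ to some $z\in Z\cap N[p]$, if one exists.

The vertices assigned to $z$ form the *star* with center $z$. Since they are interior, they all lie in the piece containing $z$. An interior vertex that lies in no star has degree at most $\kappa$.

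Partition each star into groups by the grouping assumption. This takes $\tilde O(n^2k^2/\kappa)=\tilde O(n^2/k)$ time and creates $\tilde O(n/k)$ groups in total. Let $g_P$ be the number of groups in $P$.

For each group $J$, compute $F_J$ by (∀), and run BFS from the set $F_J$. By (1), this takes $\tilde O(n^2/k)$ time in total. Note that
$$\operatorname{dist}(p,t)\le\operatorname{dist}(F_J,t)+1\qquad\text{for all }p\in J,\ t\in V. \tag{3}$$
Write $F(p)=F_J$ if $p$ lies in the group $J$, and $F(p)=\emptyset$ if $p$ lies in no group.

### 4.3 Choosing the windows

Call a piece *small* if $|\partial P|<\rho$ and $|P|\le n/k$. Otherwise call it *large*.

**Small pieces.** By (2), two targets outside $P$ with equal labels on $\partial P$ have equal labels on all of $P$. Use these equivalence classes as windows, and give each target inside $P$ its own window. The pattern assumption and (1) show that there are $\tilde O(n/k)$ windows.

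Each of these windows has $U_I=\emptyset$, and one use of Lemma 6 computes its description. The time for the piece is $\tilde O(n(1+|\partial P|)+|P|n/k)$. Summed over pieces, this is $\tilde O(n^2/k)$.

**Large pieces.** There are $O(n/(k\rho)+k)$ large pieces. For each one, apply Lemma 7 to the matrix of labels, with rows $P$ and columns $T_P$. A row or column costs one BFS in $G$. The total time is $\tilde O(n^2/k+k\rho n)$, which is $\tilde O(n^2/k)$ by (1).

The resulting blocks are the windows. There are $\tilde O(n/k)$ of them per piece, again by the pattern assumption and (1). Let $I(t)$ be the window containing $t$. For every $q\in P$, Lemma 7 gives
$$|\{t\in T_P:q\in U_{I(t)}\}|\le\beta|T_P|,\qquad\text{where }\beta=\frac{8k}{\rho}=\frac8{\kappa k}. \tag{4}$$

### 4.4 Processing a window

Let $P$ be large, let $p\in P$ be interior, and let $t\in T_P\setminus\{p\}$. Call $(p,t)$ **hard** if $\ell_t(p)<\Lambda$ and every next hop of $(p,t)$ lies in $U_{I(t)}\setminus F(p)$. Let $h_I$ be the number of hard pairs with $t\in I$.

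**Lemma 11.** The description of a window $I$ of a large piece can be computed in time
$$\tilde O\Bigl(|P|+|I|\,(1+|\partial P|+g_P+|U_I|)+h_I\Bigr).$$

*Proof.* Write $m=m_I$ and $U=U_I$.

**Step 1: compute $m$.** By (2), $m=(\min_{t\in I}f_t)^P$. Forming the minimum takes $O(|P|+|I|(1+|\partial P|))$ time. Then apply Lemma 6.

**Step 2: find $U$.** Put $L_j=\{p\in P:m(p)=j\}$. Call $(p,t)$ *tight* if $\ell_t(p)=m(p)$. A vertex is stable exactly when it is tight for every $t\in I$.

Let $p\in L_j$ be interior with $j<\Lambda$, and let $t\in I\setminus\{p\}$. Then
$$(p,t)\text{ is tight}\iff p\text{ has a neighbor }q\in L_{j-1}\text{ with }(q,t)\text{ tight}. \tag{5}$$
Indeed, such a neighbor gives $\ell_t(p)\le j$. Conversely, suppose $(p,t)$ is tight. Every next hop $q$ lies in $P$ and has $\ell_t(q)=j-1$. Also $m(q)\ge j-1$, because $m$ changes by at most one along an edge. So *every* next hop is a neighbor of the kind required in (5).

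Process the nonempty layers in increasing order. For each vertex we determine whether it is stable. For each unstable vertex we also record the targets for which it is tight. If $j=\Lambda$, all of $L_j$ is stable. For $j<\Lambda$, proceed as follows.

1. Decide the boundary vertices of $L_j$ from their known labels.
2. With one (∃) query, find the interior vertices of $L_j$ that have a stable neighbor in $L_{j-1}$. They are stable. Call the other interior vertices of $L_j$ *open*.
3. For every group $J$ containing an open vertex of $L_j$, and every $t\in I$, check whether $\operatorname{dist}(F_J,t)+1-o(t)\le j$. If so, (3) shows that these open vertices are all tight for $t$, and we do no further work on them for this $t$. Otherwise add them to a list $Q_t$. Add open vertices that lie in no group to every $Q_t$.
4. For each nonempty $Q_t$, *test* the pairs $(p,t)$ with $p\in Q_t$. By (5), this takes one (∃) query, against the unstable vertices of $L_{j-1}$ that are tight for $t$. The case $p=t$ is decided directly from the known value $\ell_t(t)$.

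The lists $Q_t$ start empty at each layer. An open vertex is tight for all targets except those whose tests it fails. So it is unstable exactly when it fails some test.

A group lies in the closed neighborhood of a vertex of $P$, so it meets at most three layers. Hence Step 2 takes $\tilde O(|P|+|I|(|\partial P|+g_P+|U|))$ time, plus $\tilde O(1)$ per test.

Each pair is tested at most once. At most $|I||U|$ tests fail, and at most $|I|$ tests have $p=t$. Every other tested pair $(p,t)$ is hard. To see this, note that its next hops lie in $L_{j-1}$, and they are unstable because $p$ is open. None lies in $F(p)$, since otherwise the check in item 3 would have succeeded.

**Step 3: fill in the table.** Use Lemma 4 once to compute, for every $v\in U$,
$$u(v)=1+\min\{m(q):q\in N[v]\cap(P\setminus U)\},$$
with $\min\emptyset=\infty$. For each $t\in I$, the function $\min\{f_t,u\}$ satisfies Lemma 10 with $W=U$. Indeed, it is exact at $t$ and at boundary vertices. If an interior vertex has a next hop outside $U$, that next hop is a stable vertex of $P$, so the function is exact there too.

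Lemma 6 therefore computes $\ell_t$ on $U$ in $\tilde O(|U|)$ time per target. ∎

### 4.5 Hard pairs are rare

**Lemma 12.** There are $O(n^2/k)$ hard pairs in total.

*Proof.* First let $p$ be an interior vertex that lies in no star. It has at most $\kappa$ neighbors. If $(p,t)$ is hard, one of them lies in $U_{I(t)}$. By (4), this happens for at most $\kappa\beta n=8n/k$ targets.

Now let $K$ be a star with center $z$ in a large piece $P$, and put $T=T_P$. For $p\in K$, the difference $\operatorname{dist}(p,t)-\operatorname{dist}(z,t)$ lies in $\{-1,0,1\}$. Fix one of these values, $\sigma$. Let $\mathcal E\subseteq K\times T$ be the set of hard pairs with difference $\sigma$, and write $|\mathcal E|=\delta|K||T|$. The stars are disjoint, so it suffices to prove $\delta=O(1/k)$.

For each $(p,t)\in\mathcal E$, fix a next hop $q=q(p,t)$ and define
$$A(p,t)=\{p'\in K:q\in N[p']\setminus F(p')\},\qquad B(p,t)=\{t'\in T:q\in U_{I(t')}\}.$$
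Every vertex of $A(p,t)$ lies in a group split by $q$. Thus $|A(p,t)|\le\alpha|K|$ for some $\alpha=\Theta(1/k)$. By (4), $|B(p,t)|\le\beta|T|$.

Put $x=\lceil1/(4\alpha)\rceil$ and $y=\lceil1/(4\beta)\rceil$. Draw $p_1,\dots,p_x\in K$ and $t_1,\dots,t_y\in T$ independently and uniformly. Define a bipartite graph $\Gamma$ on the index sets $[x]$ and $[y]$ by joining $i$ to $j$ when:

- $(p_i,t_j)\in\mathcal E$;
- $p_{i'}\notin A(p_i,t_j)$ for all $i'\ne i$;
- $t_{j'}\notin B(p_i,t_j)$ for all $j'\ne j$.

Each edge is present with probability at least $\delta\,(1-(x-1)\alpha-(y-1)\beta)\ge\delta/2$.

We claim that no $a$ left vertices of $\Gamma$ have $b$ common neighbors. Suppose otherwise, and restrict to those indices. Put $r_j=\operatorname{dist}(z,t_j)+\sigma$ and $q_{ij}=q(p_i,t_j)$. We check that they form a private grid.

1. By the definition of $\mathcal E$, we have $\operatorname{dist}(p_i,t_j)=r_j\le D$.
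2. Suppose $q_{ij}\in N[p_{i'}]$. Then $q_{ij}$ is a next hop of the hard pair $(p_{i'},t_j)$, so $q_{ij}\notin F(p_{i'})$. Hence $p_{i'}\in A(p_i,t_j)$, which forces $i'=i$.
3. Suppose $\operatorname{dist}(q_{ij},t_{j'})<r_{j'}$. Then $q_{ij}$ is a next hop of the hard pair $(p_i,t_{j'})$, so $q_{ij}\in U_{I(t_{j'})}$. Hence $t_{j'}\in B(p_i,t_j)$, which forces $j'=j$.

The converses in conditions 2 and 3 hold because $q_{ij}$ is a next hop of $(p_i,t_j)$. This contradicts the no-grid assumption and proves the claim.

Apply Kővári–Sós–Turán to $\Gamma$, take expectations, and divide by $xy$:
$$\frac\delta2\le 2y^{-1/(d+1)}+\frac{d+1}{x}=O\bigl(\beta^{1/(d+1)}+\alpha\bigr).$$
By (1), $\beta\le8k^{-(d+1)}$. Therefore $\delta=O(1/k)$. ∎

**Proof of Proposition 9.** It remains to sum Lemma 11 over the windows of large pieces. For one piece, (4) gives
$$\sum_I|I||U_I|=\sum_{q\in P}|\{t:q\in U_{I(t)}\}|\le\beta|P|n=O(|P|n/k).$$
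So its windows cost
$$\tilde O\Bigl(|P|n/k+n(1+|\partial P|+g_P)+\sum_Ih_I\Bigr).$$
There are $\tilde O(n/k)$ pieces, boundary vertices and groups altogether. With Lemma 12, the total is $\tilde O(n^2/k)$. ∎

## 5. Proof of Theorem 2

Take $k=\lfloor n^\varepsilon\rfloor$ and $\kappa=k^{2d+1}$. We may assume that $n$ is large enough for $k\ge2$. Then $\rho k=k^{2d+4}$, so (1) holds.

**Grouping.** Apply Lemma 7, with $k^2$ in place of $\rho$, to the matrix with rows $q\in V$ and columns $p\in K$ that records whether $q\in N[p]$. Rows and columns are computed by (∃). Closed neighborhoods have VC-dimension at most $d$, so $\pi(m)=O(m^d)$. We obtain $|K|/k+\tilde O(k^{2d})$ groups. Those split by any one vertex have total size at most $8|K|/k$.

**No grid.** This follows from Lemma 8, with $D=\Delta$ in (b) and $D=\infty$ otherwise.

**Pieces for (a) and (c).** Apply Lemma 5 with $\theta=1/k$, computing the assignment by Lemma 6 with $f(u)=-x_u$. Vertices with the same center form a piece. The expected number of boundary vertices is at most $3n/k$. So w.h.p. one of $O(\log n)$ trials has at most $6n/k$ of them.

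Since $G$ is connected, there are $O(n/k)$ pieces. Any two vertices of a piece are at distance at most $R=O(k\log n)$ in $G$. Choose a vertex $s_P$ in each piece and run BFS from it.

It remains to choose the labels and verify the pattern assumption.

**(a)** Take $o=0$, $\Lambda=\infty$ and
$$T_P=\{t:\operatorname{dist}(s_P,t)\ge\operatorname{ecc}(s_P)-2R\}.$$
By the triangle inequality, $T_P$ contains every farthest vertex of every $p\in P$. All labels lie in $[\operatorname{ecc}(s_P)-3R,\ \operatorname{ecc}(s_P)+R]$. So the labels of $t$ on $S$ are determined by the membership of $t$ in $O(|S|R)$ balls. Duality gives $O((|S|R)^e)$ patterns with $e=2^{d+1}$.

The eccentricity of $p$ is its largest label, which we find by scanning the descriptions.

**(b)** Use the single piece $P=V$, with $T_P=V$, $o=0$ and $\Lambda=\Delta+1$. The labels of $t$ on $S$ are determined by its membership in $(\Delta+1)|S|$ balls of radius at most $\Delta$. Duality again gives the pattern bound. The diameter is at most $\Delta$ exactly when no label equals $\Delta+1$.

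**(c)** Take $T_P=V$, $o(t)=\operatorname{dist}(s_P,t)$ and $\Lambda=\infty$. All labels lie in $[-R,R]$. The labels of $t$ on $S$ are determined by the trace of its distance-encoding set on $S\times\{-R,\dots,R\}$. Sauer–Shelah gives $O((|S|R)^d)$ patterns.

For each piece and target, store the offset and a pointer into the description of the target's window. This takes $O(n^2/k)$ space. A query $(p,t)$ returns $o(t)+\ell_t(p)$ in constant time.

For each window, precompute $\max_{t\in I}o(t)$ and $\sum_{t\in I}o(t)$. The maximum and the sum of the distances from a stable vertex to $I$ then take constant time. For unstable vertices, scan the table. This gives all eccentricities and the Wiener index. ∎

## 6. Geometric applications

Objects of *constant description complexity* are defined by a fixed first-order formula over the reals with $O(1)$ real parameters. By quantifier elimination, whether two objects intersect is determined by the signs of $O(1)$ fixed polynomials in their parameters.

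### Operation (∀)

Fix a set $J$ of $s$ objects. Whether an object $q$ intersects all of them depends on the signs of $O(s)$ bounded-degree polynomials in the parameters of $q$. Treating monomials as coordinates turns these into $O(s)$ hyperplanes in $\mathbb R^L$, for a constant $L$.

Their arrangement has $O(s^L)$ faces. It can be preprocessed in $O(s^{L+1})$ time for point location in $O(\log s)$ time [10]. Store the answer at each face and locate all $n$ objects. This gives (∀) with $c=L+1$.

For a disk with center $(x,y)$ and radius $r$, the coordinates $(x,y,r,x^2+y^2-r^2)$ suffice. So $c=5$ for disks.

### Operation (∃)

**Disks.** A disk intersects some member of $A$ exactly when it intersects the additively weighted nearest neighbor of its center in $A$. So (∃) is point location in an additively weighted Voronoi diagram, which can be built in $O(|A|\log|A|)$ time [14].

**Polytopes.** Consider polytopes $\{x:Mx\le u\}$ for a fixed matrix $M$. By Farkas' lemma, the polytopes with right-hand sides $u,u'$ intersect exactly when $w\cdot u+w'\cdot u'\ge0$ for each generator $(w,w')$ of the cone $\{(w,w')\ge0:(w+w')^{\mathsf T}M=0\}$. There are constantly many generators. This is a dominance condition in constant dimension, so range trees give (∃).

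**Planar objects.** De Berg, Jansen and Lamme [4] give near-linear single-source search under the hypotheses of the next lemma. We need arbitrary source sets, so we give a direct proof. General position means that boundaries meet only in finitely many proper crossings, with no three boundaries through a point.

**Lemma 13.** Consider planar topological disks of constant description complexity in general position. If the union of any $m$ of them has complexity $\tilde O(m)$, then they support (∃).

*Proof.* We may assume that $A$ and $B$ are disjoint. Consider only the edges between $A$ and $B$.

*Isolated edges.* We first show how to find, in $\tilde O(|A|+|B|)$ time, a set of edges that includes every edge whose endpoints both have degree one. Unions can be computed in near-linear time by divide and conquer with plane sweep [15]. This works because each crossing between the boundaries of two partial unions is a vertex of their union.

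Let $uv$ be an isolated edge. If the boundaries of $u$ and $v$ cross, the crossing point lies in no other object. It is therefore a vertex of the union of $A\cup B$, and this vertex identifies $uv$.

Otherwise one object contains the other. Choose a reference point in each object. For each reference point, find an object of the opposite set that contains it, if there is one, by point location down the recursion tree of unions. This finds $uv$.

*Small degrees.* Next suppose every vertex of $B$ has at most $\lambda=O(\log n)$ neighbors in $A$. For each $j=1,\dots,\lceil\log_2n\rceil+2$, repeat the following $O(\lambda\log n)$ times. Keep each vertex of $A$ with probability $1/(2\lambda)$ and each vertex of $B$ with probability $2^{-j}$, and find the isolated edges of the sample.

Let $u\in A$ have degree $g\ge1$, and take $j$ with $1/(4g)\le2^{-j}\le1/(2g)$. With probability at least $1/8$, exactly one neighbor $v$ of $u$ is kept. Given this, with probability at least $1/(4\lambda)$, $u$ is kept and no other neighbor of $v$ is. So w.h.p. we find all of $A\cap N[B]$.

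Now halve $B$ recursively. At a node with set $B'$, compute $A\cap N[B']$ from the corresponding set at its parent. This set has size at most $\lambda|B'|$, so the total time is $\tilde O(|A|+|B|)$. The leaves reveal $B\cap N[A]$.

*General case.* Form $A=A_0\supseteq A_1\supseteq\dots\supseteq A_h=\emptyset$ by repeatedly keeping each element with probability $1/2$. W.h.p. $h=O(\log n)$, and every vertex with no neighbor in $A_{i+1}$ has $O(\log n)$ neighbors in $A_i$. For $i=h-1,\dots,0$, use the small-degree procedure to report and remove the remaining vertices of $B$ that have a neighbor in $A_i$. ∎

Corollary 3 now follows from Theorem 2(a) and (b).

### Proof of Theorem 1

Pseudodisk graphs have distance VC-dimension and distance-encoding VC-dimension at most 4 [9, Theorems 12 and 14 of the conference version]. They are closed under taking induced subgraphs. They include all disk graphs, since disks can be perturbed into general position without changing the graph. Theorem 2(c) therefore gives time $\tilde O(n^{2-1/\max\{49,c\}})$. This proves the statement for pseudodisks.

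For disks we use a better grouping. We need the following case of the partition theorem of Agarwal and Matoušek [1], obtained by stopping their partition tree at sets of size about $m/r$.

> Fix $\eta>0$ and a family of semialgebraic ranges of constant complexity in $\mathbb R^3$. For $1\le r\le m$, any $m$ points can be partitioned in $O(m^{1+\eta})$ time into $O(r)$ sets of size $O(m/r)$, so that each range contains some but not all points of only $O(r^{2/3+\eta})$ sets.

View disks as points of $\mathbb R^3$. The disks intersecting a given disk form such a range. Take $\eta=1/48$ and
$$k=\lfloor n^{5/149}\rfloor,\qquad \kappa=k^{21/5},\qquad r=(|K|+\kappa)/k.$$
If $r\ge|K|$, use singleton groups, which are never split. Otherwise the partition theorem gives $O(r)$ groups of size $O(k)$. Since $r\ge k^{16/5}$, the groups split by any disk have total size $O(|K|r^{-5/16})=O(|K|/k)$. The construction takes $O(n^{1+\eta})=O(k^2n)$ time. So the grouping assumption holds.

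Take $d=e=4$ and $c=5$. Then $\kappa\ge k^4$, $k^5\le n$, and $k(\rho k)^4=k^{149/5}\le n$, so (1) holds. The proof of Theorem 2(c), with these parameters and this grouping, gives time
$$\tilde O(n^{2-5/149})=O(n^{2-1/30}).\qquad∎$$

## 7. Heredity cannot be dropped

For sparse graphs, a VC-dimension bound on the input graph alone suffices [6]. For geometric graphs it does not, under the 3-uniform 6-hyperclique hypothesis used in [5, 7]. In its randomized form, this hypothesis says that detecting a 6-clique in a 6-partite 3-uniform hypergraph with parts of size $N$ requires $N^{6-o(1)}$ time.

**Proposition 14.** Under this hypothesis, there is a constant $d_0$ such that Diameter-2 for boxes in $\mathbb R^7$ has no truly subquadratic algorithm, even under the promise that the input graph has distance VC-dimension at most $d_0$.

*Proof.* We combine a variant of the reduction in [5] with isolation in the style of [21]. Identify each part with $[N]$. For a triple $\phi$ of vertices from distinct parts, let $\Box_\phi\subseteq[1,N]^6$ be the box obtained by fixing the three corresponding coordinates. Create the following $O(N^3)$ boxes:

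- $\Box_\phi\times[0,1]$ for each hyperedge $\phi$ on parts $1,2,3$;
- $\Box_\phi\times[3,4]$ for each hyperedge $\phi$ on parts $4,5,6$;
- $\Box_\phi\times[0,4]$ for each non-edge $\phi$ on any other three parts;
- $[1,N]^6\times[0,2]$ and $[1,N]^6\times[2,4]$.

The last two boxes put every pair within distance 2, except pairs with one box from each of the first two types. Such a pair has a common neighbor exactly when its six vertices contain a non-edge. So pairs at distance greater than 2 correspond bijectively to 6-cliques.

If there is at most one 6-clique, there are at most three distinct balls of radius at least 2. Balls of radius at most 1 have bounded VC-dimension for boxes. Hence the promise holds for an absolute constant $d_0$.

Now subsample each part at an independent random rate $2^{-j}$, with $j$ uniform in $\{1,\dots,\lceil\log_2N\rceil+2\}$. Consider the parts one at a time. If some cliques have survived so far, then with probability $\Omega(1/\log N)$ exactly one of the vertices they use in the next part survives. So if a clique exists, exactly one survives with probability $\Omega(\log^{-6}N)$.

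Run the supposed $O(n^{2-\varepsilon})$ algorithm on polylogarithmically many samples, with its success probability amplified and its running time cut off at the promised bound. Accept if any run reports diameter greater than 2. If there is no clique, every sample satisfies the promise and we reject. If there is one, w.h.p. some sample has exactly one and we accept. The total time is $\tilde O(N^{6-3\varepsilon})$, contradicting the hypothesis. ∎

Boxes support both (∃) and (∀). So, under the hypothesis, the condition on induced subgraphs cannot be removed from Theorem 2(a) or (b).
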